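# CONSTRUCTION OF MUTUALLY ORTHOGONAL LATIN SQUARES FROM NESTED ARRAYS

Claude

*Autonomous unpublished manuscript*

Let $N(n)$ be the largest number of mutually orthogonal Latin squares of order $n$. We prove that $N(n)\ge n^{1/4-\varepsilon}$ for all large $n$, and that $N(n)\ge cn^{1/4}$ for all large odd $n$. The best previously published exponents, $1/14.8$ and $1/14.3$, date from the 1980s. The proof uses Galois field projections to build nested orthogonal arrays from three primes that lie close together.

**1. Introduction.** A set of $k-2$ mutually orthogonal Latin squares of order $n$ is equivalent to an orthogonal array of strength two with $n^2$ rows, $k$ columns and $n$ levels. For prime powers, $N(n)=n-1$. For general $n$, the growth of $N(n)$ has been an open problem since Bose, Shrikhande and Parker (1960) refuted Euler's conjecture.

Chowla, Erdős and Straus (1960) proved $N(n)\gg n^{1/91}$. The exponent was raised to nearly $1/42$ by Rogers (1964), to $1/17$ by Wilson (1974), to $1/14.8$ by Beth (1983) and to $1/14.3$ by Lu (1985). Recent progress concerns individual orders [Rosin (2026)] and squares with holes [Bailey, del Valle and Dukes (2020)]. Erdős (1981) asked whether $N(n)\gg n^{1/2}$. We do not reach that exponent. We prove that, for every $\varepsilon>0$ and all sufficiently large $n$,

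$$N(n)\ge n^{1/4-\varepsilon}.$$

Our starting point is Qian, Ai and Wu (2009), called QAW below, who studied computer experiments with two levels of accuracy. They select rows of the multiplication table of a Galois field that remain balanced when the levels are collapsed by a projection. A Kronecker product then carries this nested structure into larger arrays.

We use projections to select many balanced sets of rows at once, with intersections dictated by a small design on the collapsed levels. This costs only a constant factor in the number of columns. Wilson's construction is normally applied with ingredients of orders $m$ and $m+1$, which are expensive to find by sieving. With our sets of rows it can instead use three primes at bounded distances, and Maynard (2016) supplies these.

Several other ideas are borrowed. The composition in Lemma 2 is that of Wilson (1974), with weights as in Brouwer and van Rees (1982). Lifting a small design through cosets of subspaces appears in Abel and Cheng (1994), and lifting through cyclotomic classes goes back to Wilson (1972). The transversals of Section 3.2 resemble Megyesi's sets with few directions [Rédei (1973)].

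Section 2 collects definitions and tools. Section 3 constructs arrays of order about $k^2$, and Section 4 constructs arrays of order about $k^3$. Odd orders are treated in Section 5 and even orders in Section 6. Section 7 contains closing remarks.

## 2. Notation and definitions.

2.1. *Preliminaries.* Throughout, $k$ is a large integer and arrays have $k$ columns. The letters $p,\ell,R,T$ denote primes, and $\varphi$ is Euler's function. We write $x\ll y$ for $x=O(y)$, and $x\asymp y$ for $x\ll y\ll x$.

An array of *type* $(n;h_1,\ldots,h_s)$ has $n$ symbols, among which are disjoint sets of sizes $h_1,\ldots,h_s$ called *holes*. In any two columns, an ordered pair of symbols from the same hole never occurs, and every other ordered pair occurs once. Empty holes are allowed. We call $n$ *good* if such an array exists without holes, that is, if $N(n)\ge k-2$. A hole of good size can be *filled* with an orthogonal array, which then becomes a nested subarray.

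LEMMA 1. (i) *A product of good numbers is good.*

(ii) *If $n$ is good, then type $(n;1)$ exists.*

(iii) *If $q\ge k$ is a prime power, then type $(q;1,\ldots,1)$ exists with any number of holes up to $q$.*

PROOF. Part (i) is the direct product of MacNeish (1922). For (ii), rename the symbols in each column so that one row is constant, and delete that row. For (iii), start with $k+1$ columns and treat in this way rows that agree in the last column. □

2.2. *Nets of transversals.* Let $A$ be an orthogonal array with $t$ levels and $t^2$ rows. A *transversal* is a set of $t$ rows showing every symbol once in every column. A *net* is a family of transversals divided into *bundles*. Two transversals in the same bundle must be disjoint, and two in different bundles must share exactly one row.

Give each transversal $P$ of a net an integer weight $w_P\ge0$, and let $W_1,\ldots,W_s$ be the total weights of the bundles.

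LEMMA 2. *Suppose that for each row $B$ of $A$ there is an array of order $m+\sum_{P\ni B}w_P$ with holes of sizes $w_P$, $P\ni B$. Then type $(mt+\sum W_i;W_1,\ldots,W_s)$ exists.*

PROOF. Take disjoint sets $\Omega_P$ of sizes $w_P$. Write the ingredient for $B$ on $\{1,\ldots,m\}$ together with the holes $\Omega_P$, $P\ni B$. In column $c$, replace each $j\le m$ by $(B_c,j)$. Stack all the ingredients.

In two given columns, the pair $(a,j),(a',j')$ determines one row of $A$. The symbol $(a,j)$ and a symbol of $\Omega_P$ determine one row of $P$. Symbols of $\Omega_P$ and $\Omega_{P'}$ occur together once if $P,P'$ lie in different bundles, and never otherwise. □

Each spare column of an orthogonal array gives a bundle, by grouping the rows according to their entry in it. This yields the following case.

COROLLARY 1. *Let $T\ge k+s$. Suppose that type $(m+\sum w_i;w_1,\ldots,w_s)$ exists for all $w_i\in S_i$. If each $W_i$ is a sum of $T$ members of $S_i$, with repetition allowed, then type $(mT+\sum W_i;W_1,\ldots,W_s)$ exists.*

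2.3. *Galois field projections.* Let $F=\mathrm{GF}(t)$. The Kronecker product of a column listing $F$ with the multiplication table of $F$ is an orthogonal array $A_t$. Its entry in row $(x,y)\in F^2$ and column $c\in F$ is $x+cy$.

We use two projections. If $t=q^r$, regard $F$ as polynomials of degree less than $r$ over $\mathrm{GF}(q)$. The *truncation projection* $\phi$, used by Bose and Bush (1952) and QAW, keeps the constant term. If $e\mid t-1$, the *cyclotomic projection* $\chi:F\setminus\{0\}\to\mathbb Z_e$ is a discrete logarithm modulo $e$.

Let $a_1,\ldots,a_s\in F$ be distinct. By Weil's bound, the number of $c$ for which all $\chi(c-a_i)$ take prescribed values is

$$t/e^s+O(s\sqrt t). \tag{1}$$

2.4. *Clusters of primes.* By Maynard (2016), Theorem 3.4, there is a $K\ge3$ with the following property. Fix $\eta>0$ and $K$ distinct forms $ax+b_i$ whose product has no fixed prime divisor. For large $Z$, at least three of the forms are prime for $\gg Z/\log^KZ$ integers $x\in[Z,(1+\eta)Z]$.

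Define

$$y_1=0,\qquad N_j=(2K)!\prod_{i<i'\le j}(y_{i'}-y_i),\qquad y_{j+1}=y_j+N_j,\qquad d_j=y_K-y_j.$$

Then $N_j\mid d_j$ and $d_K=0$. The numbers $d_1,\ldots,d_K$ are even, and

$$\text{they occupy fewer than }\ell/2\text{ classes modulo any odd prime }\ell. \tag{2}$$

A *pattern* is a triple $i_0<i_1<i_2\le K$. For a given pattern, put

$$D_1=d_{i_0}-d_{i_1},\quad D_2=d_{i_0}-d_{i_2},\quad \Delta=D_2-D_1,\quad D=D_1D_2\Delta,\quad l=D_1-1.$$

Thus $D$ is even, exceeds $10^4$ and divides both $N_K$ and $d_{i_2}$. Fix an integer $e$ divisible by $N_K$ and, for every pattern, by $D_1D_2\,l^{D_2}(D_2-1)(D_2-1+l\Delta)$. Put $\Lambda=e^2$.

A *unit* is a residue class prime to $\Lambda$. Call $\omega$ *admissible* if every $\omega-d_i$ is a unit. Apply Maynard's theorem to the forms $\Lambda x+\omega-d_i$ and choose the most frequent pattern. This gives the next lemma.

LEMMA 3. *Let $\omega$ be admissible, let $0<\eta\le0.1$ be fixed and let $Z$ be large. For some pattern there is a set $\mathcal M$ of $\gg Z/\log^KZ$ primes $M\in[Z,(1+\eta)Z]$ such that $M\equiv\omega-d_{i_0}\pmod\Lambda$ and both $M_1=M+D_1$ and $M_2=M+D_2$ are prime.*

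We call $(M,M_1,M_2)$ a *cluster*. Note that $M_2\equiv\omega\pmod D$.

2.5. *Distribution of primes.* We need four classical results. See Iwaniec and Kowalski (2004) and, for (d), Halberstam and Richert (1974).

(a) *Three primes.* Fix an even modulus and a class $a$ prime to it. Every large $N\equiv3a$ is a sum of three primes in the class $a$, each in $[0.3N,0.4N]$. This form of Vinogradov's theorem is contained in Green and Tao (2010).

(b) *Twisted prime number theorem.* For fixed $A$, uniformly in $r\le\log^AY$, $\gcd(a,r)=1$ and $|\xi|\le Y^A$,

$$\sum_{R\le Y,\ R\equiv a\ (r)}R^{-i\xi}\log R=\frac{Y^{1-i\xi}}{(1-i\xi)\varphi(r)}+O\Big(\frac Y{\log^AY}\Big).$$

This follows from Siegel's theorem and the Vinogradov–Korobov zero-free region for Dirichlet $L$-functions [see Khale (2022)].

(c) *Fourier approximation.* Let $\theta(w)=\log w$ for prime $w$, and $\theta(w)=0$ otherwise. Let $\psi_\ell(w)=-1$ if $\ell\mid w$, and $\psi_\ell(w)=1/(\ell-1)$ otherwise. Following Heath-Brown (1985), put

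$$\theta_z(w)=\sum_{d\le z,\ d\text{ squarefree}}\ \prod_{\ell\mid d}\psi_\ell(w).$$

For every $A$ there is a $B$ such that, for $z\asymp\log^BY$ and every interval $I\subset[1,Y]$,

$$\sup_\xi\Big|\sum_{w\in I}(\theta-\theta_z)(w)\exp(2\pi i\xi w)\Big|\ll \frac Y{\log^AY}.$$

This is the Siegel–Walfisz theorem on major arcs and Vinogradov's estimate on minor arcs.

(d) *Sieve bounds.* An interval of length $Y\ge2$ contains $O(Y/\log Y)$ primes. If $E=|aa'(ab'-a'b)|\ne0$, it contains $O((E/\varphi(E))^2Y/\log^2Y)$ integers $y$ for which $ay+b$ and $a'y+b'$ are both prime.

Now let $z$ be at most a fixed power of $\log Y$, with $Y$ large. Removing at most two classes modulo each prime in $[5,z]$ leaves $\gg Y/\log Y$ integers of the interval. Also, there are $\gg Y/\log^2Y$ primes $t\equiv1\pmod e$ in $[Y,(1+\eta)Y]$ for which $(t-1)/e$ has no prime factor up to $z$. Both lower bounds follow from the fundamental lemma, the second with the Bombieri–Vinogradov theorem.

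The next lemma is a standard mean-square consequence of (b).

LEMMA 4. *Fix $A,C\ge1$. Let $Z\ge k$, $Z\sqrt k\le X\le k^5$ and $H=X/k$. Let the weights $0\le\alpha_c\le C$ be supported on integers in $[Z,CZ]$. For all $x\in[X,2X]$ outside $O(k/\log^Ak)$ intervals of length $H$,*

$$\sum_c\alpha_c\sum_{R\equiv a\ (r),\ cR\in I}\log R=\frac{|I|}{\varphi(r)}\sum_c\frac{\alpha_c}c+O\Big(\frac H{\log^Ak}\Big)$$

*for every interval $I\subset[x-CH,x+CH]$, every $r\le\log^Ak$ and every $a$ prime to $r$.*

PROOF. Fix $r$ and $a$, and put $Y=X/Z$ and $\delta=1/(k\log^Ak)$. On $[Y/(2C),3Y]$, let $\rho$ be the measure with mass $\log R$ at each prime $R\equiv a$, minus $dy/\varphi(r)$. Put

$$f(v)=\sum_c\alpha_c\,\rho\{y:v<\log(cy)\le v+\delta\}.$$

By Plancherel's theorem,

$$\int|f|^2\ll\int\min(\delta,|\xi|^{-1})^2\Big|\int y^{-i\xi}d\rho\Big|^2\Big|\sum_c\alpha_cc^{-i\xi}\Big|^2d\xi.$$

The integral against $\rho$ is always $O(Y)$. By (b), it saves any power of $\log k$ when $|\xi|\le k^{10}$. By the mean value theorem for Dirichlet polynomials, the last factor has integral $O((U+Z)Z)$ over $|\xi|\le U$. Summing over dyadic ranges gives $\int|f|^2\ll\delta^2X^2/\log^{6A}k$.

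Cut the $v$-axis into intervals of length $1/k$. On all but $O(k/\log^{4A}k)$ of them, $\int|f|\le\delta X/(k\log^Ak)$. For every $r$ and $a$, exclude the $x$ for which $\log x$ is within $2C/k$ of an exceptional interval.

For the remaining $x$, integrate $\delta^{-1}$ times the weighted count of products with $v<\log(cR)\le v+\delta$. Integrating over windows contained in $I$ gives a lower bound for the required sum, and integrating over windows meeting $I$ gives an upper bound. Both differ from the main term by $O(\delta X+H/\log^Ak)$. □

**3. Construction of arrays from a cluster.** Fix a cluster with $M\ge k$. We construct nets in $k$ columns of $A_t$ such that each row lies in $0$, $D_1$ or $D_2$ transversals. With $m=M$ and all weights equal to one, Lemma 1(iii) then provides every ingredient for Lemma 2.

3.1. *Using the truncation projection.* Fix $p$, and let $\Lambda'$ be the largest divisor of $\Lambda$ prime to $p$. Choose a power $\kappa\ge\Lambda$ of $p$ with $\kappa\equiv p\pmod{\Lambda'}$. Then choose a sufficiently large power $Q$ of $p$ with $Q\equiv1\pmod{\Lambda'}$. Put $q=\kappa Q$, so that $q\equiv\kappa\pmod\Lambda$.

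Let $s\le7$ and $u_1,\ldots,u_s\in\{1,1+D\}$, and put $\lambda=1-8D+\sum(u_i-1)$. We begin with the small design.

LEMMA 5. *There is a set $V$ of $(D_2-1)q+\lambda\kappa$ points, with a partition into groups and a family of blocks, such that:*

(i) *there are at most $q$ groups, of which $s$ have sizes $u_i\kappa$ and the others have size $\kappa$;*

(ii) *two points lie in one block if their groups differ, and in none otherwise;*

(iii) *there are fewer than $q^2$ blocks, each has size $D_1$ or $D_2$, and each point lies in exactly $q$ of them.*

PROOF. Partition $V$ as in (i). If $v$ lies in a group of size $u\kappa$, put $\beta_v=(u-\lambda)\kappa/\Delta$. This is a positive multiple of $D_1D_2$, bounded independently of $Q$. We first place each $v$ in $\beta_v$ blocks of size $D_1$.

Call the $s$ listed groups *special*, along with fewer than $D_1$ others, so that the number of special groups is $D_2$ modulo $D_1$. The remaining points are *ordinary*. Their number is divisible by $D_1$.

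For each special point $v$, form $\beta_v$ blocks consisting of $v$ and $D_1-1$ ordinary points, never using an ordinary group twice. The number of ordinary points used is divisible by $D_1$.

Next partition the unused ordinary points into blocks of size $D_1$. Then partition all the ordinary points a further $\beta-1$ times, where $\beta$ is their common value of $\beta_v$. At each stage, only $O(1)$ pairs at any point are within a group or already covered. The partitions therefore exist by the theorem of Hajnal and Szemerédi (1970): a graph of order $N$ divisible by $D_1$, with minimum degree at least $(1-1/D_1)N$, has a partition into $D_1$-cliques.

In the graph of pairs still to be covered, $v$ has degree

$$|V|-u\kappa-(D_1-1)\beta_v=(D_2-1)(q-\beta_v).$$

Since $D_2$ divides $|V|$ and every $\beta_v$, the number of edges is divisible by $\binom{D_2}2$. By Barber et al. (2016), Theorem 1.2, a large graph with these two divisibility properties decomposes into $D_2$-cliques if its minimum degree is at least $(1-c)|V|$, where $c=c(D_2)>0$. Our minimum degree is $|V|-O(1)$.

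Take these cliques as the remaining blocks. Each point now lies in $q$ blocks, and the number of blocks is $|V|q/D_2+O(q)<q^2$. □

Let $t=q^r$, where $r>1$ and $r\equiv1\pmod{\varphi(\Lambda)}$, and put $\sigma=t/Q$. These numbers $\sigma$ form a geometric progression $\Sigma_p$ with ratio greater than $100$. Each is divisible by $\Lambda/\Lambda'$ and congruent to $p$ modulo $\Lambda'$.

Let $F_0=\ker\phi$. The values of $(\phi(x),\phi(y))$ divide the rows of $A_t$ into $q^2$ *cells*. Assign distinct cells to the blocks of Lemma 5 and distinct slopes in $\mathrm{GF}(q)$ to its groups. For each point $v$ and block $G\ni v$, choose a row $(x_{vG},y_{vG})$ in the cell of $G$, independently and uniformly. If the group of $v$ has slope $a$, define

$$P_{v,z}=\bigcup_{G\ni v}\{(x_{vG}+z-ay,\ y_{vG}+y):y\in F_0\},\qquad z\in F_0.$$

Finally, put $b=b(M)=(M_2-1)Q+1-8D$.

THEOREM 1. *There is a constant $C_p\ge9$ such that, for $\sigma\in\Sigma_p$ with $\sigma\ge C_pk$, there is an array of type*

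$$\Big(\sigma b+\sigma\sum(u_i-1);\ \sigma u_1,\ldots,\sigma u_s,\ M\Big).$$

PROOF. For $v\in G$, the sets $P_{v,z}$ partition the cell of $G$. Since $F_0$ is a vector space over $\mathrm{GF}(q)$, two pieces of a cell with different slopes meet once. The sets therefore intersect as a net requires, with one bundle for each group. Each row lies in $0$, $D_1$ or $D_2$ of them.

Let $c\notin\mathrm{GF}(q)$. In column $c$, each piece of $P_{v,z}$ shows a coset of $(c-a)F_0$. Hence $P_{v,z}$ shows every symbol once exactly when the $q$ values

$$\phi\big((x_{vG}+cy_{vG})/(c-a)\big),\qquad G\ni v,$$

are distinct. The functional $x\mapsto\phi(x/(c-a))$ is not a $\mathrm{GF}(q)$-multiple of $\phi$, so it is nonzero on $F_0$. These values are therefore independent and uniform.

Thus column $c$ works for all the sets with probability $(q!/q^q)^{|V|}$, which does not depend on $t$. If $C_p$ is large, some choice leaves $k$ such columns.

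Lemma 2 gives an array of order $Mt+|V|t/q=\sigma b+\sigma\sum(u_i-1)$. Its holes have sizes $\sigma u_i$ and $\sigma$, and we fill the unwanted ones. Some cell has no block, and each row of that cell carries an ingredient of order $M$ without holes. Delete one such ingredient and rename its symbols in each column. This creates the hole of size $M$. □

3.2. *Using the cyclotomic projection.* Here the small design is a list of $e$ words on the letters $1,\ldots,l$. Write

$$e=\rho D_1D_2l^{D_2-2}(D_2-1+l\Delta),\qquad e'=\rho D_1D_2l^{D_2-2}(D_2-1).$$

Then $\rho$ is an integer and $e'\mid\Lambda$. List:

- every word of length $D_2$, each $\rho D_1$ times;
- every constant word of length $D_1$, each $\rho D_2\Delta l^{D_2-2}$ times;
- the *plain* word $12\cdots l$, $e-e'$ times.

The first two kinds contain each letter $e'$ times. They are longer than $l$, so there are fewer than $e'$ of them. Add empty words to reach $e$ words, and index the list by $\mathbb Z_e$.

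Each letter occurs $e$ times in all. Each ordered pair of letters $(i,j)$ occupies exactly $e$ ordered pairs of distinct positions within a word. Indeed, the first kind contributes $e'$. The other $e-e'$ come from the second kind if $i=j$, and from the third if $i\ne j$.

EXAMPLE 1. The list makes sense for any $2\le D_1<D_2$. For $D_1=2$, $D_2=6$ and $\rho=1$, it has $2$ copies of $111111$, $24$ of $11$, $48$ of $1$ and $34$ empty words. There are $108$ words, $108$ positions and $108$ ordered pairs of positions.

Let $t=ef+1\ge C_0k$ be prime, where $f$ is odd and $C_0$ is a large constant. Then $\chi(-1)=e/2$. Let $u(\pi)$ be the index of the word containing position $\pi$. Choose distinct slopes $a_\pi\in F$ so that, for all letters $i$ and $j$,

$$u(\pi)+\chi(a_\pi-a_{\pi'})\ \text{ runs once through }\mathbb Z_e \tag{3}$$

as $(\pi,\pi')$ runs through the pairs of positions just counted.

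To do this, prescribe the values bijectively when $i<j$. When $i=j$, orient the $e/2$ unordered pairs and prescribe $0,\ldots,e/2-1$. Reversing a pair adds $e/2$, so these prescriptions imply (3). By (1), the slopes can be chosen one at a time.

By (1) again, there are $k+l$ further elements $c\in F$ such that $u(\pi)+\chi(c-a_\pi)$ runs through $\mathbb Z_e$ on the positions of each letter. In these columns of $A_t$, the sets

$$P_{i,z}=\{(z,0)\}\cup\bigcup_{\pi\text{ carrying }i}\{(z-a_\pi y,\,y):\chi(y)=u(\pi)\},\qquad z\in F,$$

are transversals. Any two meet once: by (3) if their values of $z$ differ, and in $(z,0)$ otherwise. Make each of them a bundle.

Form one more bundle from the transversals $F\times\{y\}$, where $y=0$ or $\chi(y)$ indexes a plain word. There are $t-e'f$ of these, and each meets every $P_{i,z}$ once. Every row lies in $0$, $D_1$ or $D_2$ transversals.

Put $m_t=(M_1-1)t$. Lemma 2, followed by filling the holes of size one, gives an array $\mathcal A_1$ of type $(m_t+t-e'f;\,t-e'f)$. We may also use the $l$ spare columns as bundles and take $m=M-l$. This gives an array of type

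$$(m_t+t-e'f;\ t,\ldots,t,\ t-e'f), \tag{4}$$

with $l$ holes of size $t$.

THEOREM 2. *Let $t=ef+1$ and $R=ef'+1$ be primes at least $C_0k$, with $f$ and $f'$ odd and coprime. If $W=tR-e'N$ for an integer $N\in[ff',fR]$, then type $(m_tR+W;W)$ exists.*

PROOF. Fix a plain word, with index $u_0$. Replace each $P_{i,z}$ by the line $x+a_\pi y=z$, where $\pi$ is the position of $i$ in that word, and use all the sets $F\times\{y\}$. This net has $l+1$ bundles. After filling $l$ holes, it gives an array $\mathcal A_0$ of type $(m_t+t;t)$.

A row $B=(x,y)$ with $\chi(y)=u_0$ lies in transversals with the same labels in both nets. We can therefore use the same ingredient $\mathcal E_B$ for it in $\mathcal A_0$ and $\mathcal A_1$.

Write $N=\alpha f+\beta f'$ with $0\le\beta<f$. Then $0\le\alpha\le R$. Apply Corollary 1 with the prime $R$ and one bundle, using $\mathcal A_1$ on $\alpha$ transversals and $\mathcal A_0$ on the others. The hole has size $tR-\alpha e'f$.

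Fix $y$ with $\chi(y)=u_0$. For each $B\in F\times\{y\}$, the $R^2$ copies of $\mathcal E_B$ form an array of order $M_1R$ with $l+1$ holes of size $R$, up to the naming of symbols in each column. Its last hole consists of the $R$ copies of the symbol labelled $y$. These copies occur only in these $t$ arrays. In each column, the other symbols of the $t$ arrays partition the $m_tR$ symbols outside the large hole.

Replace each of the $t$ arrays by (4), with $R,f'$ in place of $t,f$. Keep the first $l$ holes, and use one common set of $R-e'f'$ symbols for the last. The same pairs outside the large hole are covered, and each new symbol meets each outside symbol once. The large hole has therefore shrunk by $e'f'$. Do this for $\beta$ of the $f$ available values of $y$. □

## 4. Obtaining larger arrays from those of Section 3.

4.1. *Orders divisible by a large prime power.* Fix $p$, an admissible $\omega$ and a unit $\nu$. Put $b_\omega=(\omega-1)Q+1$. This is a unit, and $b(M)\equiv b_\omega\pmod D$ for the clusters of Lemma 3.

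Let $\sigma\in\Sigma_p$ and suppose that

$$C_pk\le\sigma\ll k,\qquad 2k\le Z\ll k,\qquad X\le k^5,\qquad h:=X/(QZ)\ge6\sigma k.$$

Take $\mathcal M$ from Lemma 3. For $x\in[X,2X]$, let $\mathcal S(x)$ be the set of pairs $(M,R)$ with

$$M\in\mathcal M,\qquad R\equiv\nu\pmod\Lambda,\qquad x-2001h\le\sigma b(M)R\le x-2000h.$$

Each such pair satisfies $h/3\le\sigma R\le3h$.

THEOREM 3. (i) *For $x$ outside $O(k/\log^2k)$ intervals of length $h$,*

$$|\mathcal S(x)|\ge c_p|\mathcal M|h/(\sigma Z\log k),$$

*where $c_p>0$ depends only on $p$.*

(ii) *Let $(M,R)\in\mathcal S(x)$ and $0\le s\le4$. Suppose that $|n-x|\le1000h$, that $w_1,\ldots,w_s\in[3h,6h]$, and that $n\equiv\sigma b_\omega\nu$ and $w_i\equiv\sigma\nu$ modulo $\sigma\Lambda$. Then type $(n;w_1,\ldots,w_s,MR,1)$ exists.*

PROOF. For (i), apply Lemma 4 at scale $X/\sigma$ to the integers $c=b(M)$.

For (ii), put $I_i=w_i/\sigma$, so that $R\le I_i\le20R$. We have $200R\le n/\sigma-bR\le10^4R$. Hence

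$$N=n/\sigma-bR+3R-\sum_{i\le s}(I_i-R)$$

lies in $[127R,10003R]$, and $N\equiv3R\pmod D$. By (a), it is a sum of three primes $I_{s+1},I_{s+2},I_{s+3}\equiv R\pmod D$ in $[R,(1+D)R]$.

Every $I_i$ is now a sum of $R$ members of $\{1,1+D\}$. Apply Corollary 1 with $m=\sigma(b-s-3)-M$, with $s+3$ weight sets $\{\sigma,\sigma(1+D)\}$ and with one weight set $\{M\}$. Theorem 1 supplies the ingredients. The result has order $n$ and holes of sizes $\sigma I_i$ and $MR$. By Lemma 1, the three auxiliary holes can be filled, leaving a hole of size one in one of them. □

The holes of sizes $MR$ and $1$ will be filled without comment when they are not needed.

4.2. *Orders without small prime factors.* The arrays of Theorem 2 can be completed whenever $W$ is prime. We show that this reaches most orders of a certain kind.

THEOREM 4. *There are constants $B$ and $C$ with the following property. For admissible $\omega$ and large $k$, there is a class $\gamma$ modulo $\Lambda$ with $\gamma\equiv\omega-d_i\pmod e$ for some $i$. For every $X\in[Ck^3,k^4]$, all but $O(X/\log^3k)$ of the integers $n\equiv\gamma\pmod\Lambda$ in $[X,2X]$ having no prime factor up to $\log^Bk$ are good.*

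PROOF. Let $Z=C_0k$, let $\eta$ be small and take $\mathcal M$ from Lemma 3. By (d), there is a set $\mathcal T$ of $\gg k/\log^2k$ primes $t=ef+1\in[Z,(1+\eta)Z]$, all in one class modulo $\Lambda$, for which $f$ has no prime factor up to $\log^{K+8}k$. We use primes $R=ef'+1\equiv1+e\pmod\Lambda$, so that $f'$ is odd. Let $\gamma$ be the common class of $M_1tR$.

It suffices to treat $n\in[X,(1+\eta)X]$. Put $H=X/k$. If $n=m_tR+W$ with $W\ll H$, then $tR=(1+O(\eta))X/Z$. The range of $W/(tR)$ in Theorem 2 tends to $[1-e'/e,\,1-e'/e^2]$. For small $\eta$, one interval $I$, with length and endpoints $\asymp H$, lies in the range of $W$ for all these triples $(M,t,R)$.

If $n\equiv\gamma$, then $W\equiv tR\pmod\Lambda$. So $n$ is good whenever $W\in I$ is prime and $\gcd(f,f')=1$.

Let $\alpha_c\le2$ count the pairs $(M,t)$ with $m_t=c$. For $N\in[X/2,2X]$, put $a(N)=\sum_{cR=N}\alpha_c\log R$, which is $O(\log k)$. Define

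$$r(n)=\sum_{W\in I}a(n-W)\theta(W),$$

and define $r_z(n)$ in the same way from $\theta_z$, where $z=\log^Bk$. By (c) and Parseval's identity, a large $B$ gives

$$\sum_n|r(n)-r_z(n)|^2\ll XH^2/\log^{2K+9}k. \tag{5}$$

Now let $n\equiv\gamma$ have no prime factor up to $z$. Expand $\theta_z$, split $c$ and $R$ into classes modulo $\mathrm{lcm}(d,\Lambda)$, and apply Lemma 4 with a large $A$. Apart from $O(X/\log^3k)$ values of $n$, we obtain

$$r_z(n)=\frac{|I|}{\varphi(\Lambda)}\sum_c\frac{\alpha_c}c\sum_{d\le z,\ d\text{ squarefree}}\ \prod_{\ell\mid d}s_\ell+O\Big(\frac H{\log^{K+3}k}\Big).$$

Here $s_\ell$ is the mean of $\psi_\ell(n-cR)$ over the permitted classes of $R$.

If $\ell\mid c\Lambda$, then $\ell\nmid n-cR$, so $s_\ell=1/(\ell-1)$. Otherwise $\ell\ge5$, exactly one class of $R$ gives $\ell\mid n-cR$, and $s_\ell=-1/(\ell-1)^2$. Group the terms by $\gcd(d,c\Lambda)$. Each group is a positive factor times a sum that is at least

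$$2-\prod_{\ell\ge5}\big(1+(\ell-1)^{-2}\big)>1/2.$$

The group containing $d=1$ has factor one. Hence $r_z(n)\gg H/\log^{K+2}k$. By (5), the same holds for $r(n)$, with $O(X/\log^3k)$ further exceptions.

Each $f$ has $O(\log k)$ prime factors, all greater than $\log^{K+8}k$. So only $O(X/\log^{K+7}k)$ triples have $\gcd(f,f')>1$, and they contribute $O(XH/\log^{K+6}k)$ to $\sum_nr(n)$. Their contribution to $r(n)$ exceeds $H/\log^{K+3}k$ for only $O(X/\log^3k)$ values of $n$. Every remaining $n$ is good. □

**5. Construction for odd orders.** We now combine arrays from Theorem 3 in two different characteristics, arranged to have three holes of the same sizes. A third characteristic is used to fill the fourth hole.

THEOREM 5. *There is a constant $c>0$ such that $N(n)\ge cn^{1/4}$ for all large odd $n$.*

PROOF. Put $U=n^{1/4}$, $h=U^2$ and $k=\lfloor c_0U\rfloor$, where $c_0$ is a small constant.

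*Residue classes.* By (2), we can choose admissible $\omega_1$ and $\omega_2$ such that:

- $\omega_1\equiv1$ and $\omega_2\equiv-1\pmod{12}$;
- $\omega_1\not\equiv1$ and $\omega_2\not\equiv\omega_1,\ \omega_1-1$ modulo each prime factor $\ell\ge5$ of $\Lambda$;
- if $3\mid n$, then $\omega_1\equiv1+n$ modulo $3^a$, the largest power of $3$ dividing $\Lambda$.

Put $\nu=(1-\omega_1+\omega_2)^{-1}$ modulo $\Lambda$. Then

$$1-\nu\equiv(\omega_2-\omega_1)\nu\pmod\Lambda,\qquad \gcd(1-\nu,\Lambda)=2. \tag{6}$$

Choose a unit $\tau\equiv\nu^{-1}\pmod{3^a}$ such that $\gamma_0=n-(\omega_1-1)\nu\tau$ is divisible by no prime factor $\ell\ge5$ of $\Lambda$. The class $\gamma_0$ is odd. It is a unit if $3\nmid n$, and it is divisible by $3^a$ otherwise.

Fix distinct primes $p_1,p_2,p_3\equiv1\pmod\Lambda$, except that $p_3=3$ when $3\mid n$. Let $\sigma_i$ be the least member of $\Sigma_{p_i}$ that is at least $C_{p_i}k$. Then $\sigma_1\equiv\sigma_2\equiv1\pmod\Lambda$. In characteristic $p_3$, there is a unit $\nu_3$ with $\sigma_3b_{\omega_1}\nu_3\equiv\gamma_0\pmod\Lambda$.

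We apply Theorem 3 three times, each time with $Z=X/(Qh)$. The parameters $(p,\omega,\nu,X)$ are

$$(p_1,\omega_1,\nu,U^3/2),\qquad(p_2,\omega_2,\nu,U^3/2),\qquad(p_3,\omega_1,\nu_3,4U^3).$$

For small $c_0$, its hypotheses hold and $\sigma_i\Lambda\le U/100$ for each $i$.

*Choice of $T$.* There are $\gg k/\log k$ primes $T\equiv\tau\pmod\Lambda$ in $[U,1.5U]$. For each of them, choose $W_0\in[4hT,5hT]$ with

$$W_0\equiv n\pmod{\sigma_1},\qquad W_0\equiv n+T\pmod{\sigma_2},\qquad W_0\equiv\sigma_3b_{\omega_1}\nu_3\pmod{\sigma_3\Lambda}.$$

The numbers $n/T$ are $\gg h$ apart. Each value of $W_0$ arises from $O(1)$ primes $T$. Distinct values of $W_0$ are congruent modulo $\sigma_1\sigma_3$, so they too are $\gg h$ apart.

By Theorem 3(i), we can therefore fix $T$ so that $\mathcal S(n/T)$ is nonempty in the first two applications and $\mathcal S(W_0)$ is nonempty in the third. In particular, $W_0$ is good.

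*Ingredients.* Choose $m$ with $n-mT-W_0\in[13hT,14hT]$ and

$$m\equiv0\pmod{\sigma_1},\qquad m\equiv-1\pmod{\sigma_2},\qquad m\equiv(\omega_1-4)\nu\pmod\Lambda.$$

Let $S_0$ consist of the multiples of $\sigma_1$ in $[3h,6h]$ that are congruent to $\nu$ modulo $\Lambda$. Let $S$ consist of the multiples of $\sigma_2$ in $S_0$.

For $w_0\in S_0\cup\{1\}$ and $w_1,w_2,w_3\in S$, type $(m+\sum w_i;w_0,\ldots,w_3)$ exists by Theorem 3(ii). Indeed, its order is within $50h$ of $n/T$. If $w_0\in S_0$, the order is a multiple of $\sigma_1$ congruent to $\omega_1\nu$ modulo $\Lambda$. If $w_0=1$, it is a multiple of $\sigma_2$ congruent to $\omega_2\nu$, by (6).

*Holes.* A sum of $T'$ members of $S_0$, or of $S$, can take every value in $[3.1hT',5.9hT']$ that lies in the appropriate residue class.

By (6), there is an integer $0\le u<\sigma_1\Lambda$ with

$$u\equiv W_0\pmod{\sigma_1},\qquad(1-\nu)u\equiv W_0-\nu T\pmod\Lambda.$$

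Since $u\le T/100$, the number $W_0$ is a sum of $u$ ones and $T-u$ members of $S_0$.

Finally, $(n-mT-W_0)/(\sigma_1\sigma_2)$ is an integer congruent to $3\nu T$ modulo $\Lambda$. By (a), we can write $n-mT-W_0=W_1+W_2+W_3$. Here each $W_i$ lies in $[3.9hT,5.6hT]$ and is $\sigma_1\sigma_2$ times a prime that exceeds $k$ and is congruent to $\nu T$. So each $W_i$ is good and is a sum of $T$ members of $S$.

Corollary 1 gives type $(n;W_0,W_1,W_2,W_3)$, and all four holes can be filled. □

**6. Construction for even orders.** For even $n$ we use a single bundle. Weight zero requires a good odd order $m$, which Theorem 4 provides. The other weights are odd holes $MR$ in arrays of even order, which Theorem 3 provides with $p=2$. We need three such weights for the same $m$, and we find them by pigeonholing over several members of $\Sigma_2$.

THEOREM 6. *For every $\varepsilon>0$, we have $N(n)\ge n^{1/4-\varepsilon}$ for all large even $n$.*

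PROOF. Assume $\varepsilon<1/4$ and put

$$k=\lfloor n^{1/(4+3\varepsilon)}\rfloor,\qquad L=(n/k^4)^{1/3}\asymp k^\varepsilon,\qquad X=k^3L.$$

It suffices to show that $n$ is good.

*Residue classes.* By (2), there is an admissible $\omega$ with $\omega-d_i\not\equiv n\pmod\ell$ for all $i$ and all odd $\ell\mid\Lambda$. Take $\gamma$ from Theorem 4. Both $\gamma$ and $n-\gamma$ are units. Let $\mathcal P$ be the set of primes $T\in[kL^2/2,kL^2]$ with $\gamma T\equiv n-\gamma\pmod\Lambda$. Then $|\mathcal P|\asymp kL^2/\log k$, and $n/T\in[X,2X]$ for $T\in\mathcal P$.

By (2) again, there is an admissible $\omega'$ for which every $\omega'+d_i$ is a unit. Use Section 4.1 with $p=2$, $\omega'$, $Z=2k$ and $h=X/(2kQ)$.

The class of $\sigma b_{\omega'}-M$ modulo $\Lambda$ is the same for all $\sigma\in\Sigma_2$ and $M\in\mathcal M$. It is odd, and it is congruent to $\omega'+d_{i_0}$ modulo the odd part of $\Lambda$. We may therefore choose the unit $\nu$ so that $(\sigma b_{\omega'}-M)\nu\equiv\gamma$.

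Let $\sigma_1<\cdots<\sigma_J$ be the first $J$ members of $\Sigma_2$ that are at least $C_2k$. The constant $J$ is chosen below. Write $\mathcal S_j(x)$ for the corresponding sets.

To $(M,R)\in\mathcal S_j(x)$ attach the weight $g=MR\le h$ and the class $\sigma_jb_{\omega'}\nu-g$ modulo $\sigma_j\Lambda$. This is one of the $\sigma_j$ classes lying over $\gamma$. By Theorem 3(ii),

$$\text{type }(m+g;g)\text{ exists for every }m\text{ in this class with }|m-x|\le h. \tag{7}$$

*Counting coincidences.* In this step, implied constants may depend on $\varepsilon$ but not on $J$. Put $Y_j=h/\sigma_j$ and $s_j=|\mathcal M|Y_j/(k\log k)$. Let $E_j(x)$ count the ordered pairs of distinct members of $\mathcal S_j(x)$ that have the same class. We claim that

$$\sum_{T\in\mathcal P}E_j(n/T)\ll|\mathcal P|\,s_j^2/\sigma_j. \tag{8}$$

Let $(M,R)$ and $(M',R')$ be such a pair. Since $b(M)-QM$ is constant,

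$$MR-M'R'=\sigma_jd,\qquad 0<|d|\ll Y_j/\sigma_j\ll L. \tag{9}$$

Here $d\ne0$ because $R$ and $R'$ exceed both $M$ and $M'$. A common prime factor of $MR$ and $M'R'$ would exceed $k$ and divide $d$. So these two numbers are coprime.

For fixed $M,M',d$, the solutions of (9) have the form $R=R_0+M'y$, $R'=R_0'+My$, with $y$ in an interval of length $O(Y_j/k)$. By (d), the number of prime solutions is

$$\ll\Big(\frac{|d|}{\varphi(|d|)}\Big)^2\frac{Y_j}{k\log^2k}.$$

The first factor has bounded mean. Summing over $M,M',d$ gives $O(ks_j^2/\sigma_j)$ quadruples.

Each quadruple confines $n/T$ to an interval of length $h$, and hence confines $T$ to an interval of length at most $L^2$. By (d), that interval contains $O(|\mathcal P|/k)$ primes. This proves (8).

*Finding three weights.* The last observation also shows that the exceptional intervals in Theorem 3(i) affect only $o(|\mathcal P|)$ primes. By (8) and Markov's inequality, at least a third of the $T\in\mathcal P$ have the following property. For at least $J/2$ indices $j$,

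$$|\mathcal S_j(n/T)|\gg s_j\quad\text{and}\quad E_j(n/T)\ll s_j^2/\sigma_j,$$

with constants independent of $J$.

Fix such a $T$ and such a $j$. Classes attached to only one pair account for at most $\sigma_j=o(s_j)$ pairs. By the Cauchy–Schwarz inequality, at least $\delta\sigma_j$ classes are attached to two or more pairs, where $\delta=\delta(\varepsilon)>0$. Call these classes *double at $j$*.

Take $J=\lceil4/\delta\rceil$. From now on, constants may depend on $J$. Consider the $\sigma_J$ classes modulo $\sigma_J\Lambda$ that lie over $\gamma$. On average, such a class reduces to a double class at two or more indices. Hence at least $\sigma_J/J$ of them do so at two indices $j<j'$. Call these classes *rich*.

For a rich class, take two weights $g,g'$ from index $j$ and one weight $g''$ from index $j'$. All three are odd, are $\asymp k^2L$ and are congruent modulo $\sigma_1$. By (9) and $\sigma_{j'}>100\sigma_j$,

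$$\gcd(g,g')=1,\qquad 0<|g-g'|\ll kL,\qquad g''\le g/2.$$

*Sums of the weights.* The integer solutions of $a_1g+a_2g'+a_3g''=0$ form a plane lattice of covolume $O(k^2L)$. Every solution has $a_1+a_2+a_3\equiv0\pmod{\sigma_1}$. If this sum is nonzero, the vector has length $\gg k$. If the sum is zero and the vector is nonzero, then $a_2(g'-g)=a_3(g-g'')$ with $a_3\ne0$, so again $|a_2|\gg k$. By Minkowski's second theorem, the lattice has covering radius $O(kL)=o(T)$.

Let $\delta'>0$ be a small constant and let $W\in[\delta'hT,2\delta'hT]$ be an integer. The equation $a_1g+a_2g'+a_3g''=W$ has integer solutions. It also has a real solution with three equal coordinates, which are $\gg T$ and at most $T/4$. Some integer solution lies within $o(T)$ of this one. Its coordinates are nonnegative and sum to at most $T$.

Thus $W$ is a sum of $T$ members of $\{0,g,g',g''\}$. Call $(m,T)$ a *candidate* if $m$ lies in a rich class for $T$ and $W=n-mT\in[\delta'hT,2\delta'hT]$. By (7) and Corollary 1, $n$ is good as soon as some candidate has both $m$ and $W$ good.

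*Choosing a candidate.* Every candidate has $m\equiv W\equiv\gamma\pmod\Lambda$. For fixed $T$ and a fixed rich class, the values of $m$ form a progression with difference $\sigma_J\Lambda$ and $\asymp kL$ terms. By (d), for $\gg kL/\log k$ of these terms, neither $m$ nor $W$ has a prime factor up to $\log^Bk$. The number of such candidates is therefore

$$\gg\frac{kL^2}{\log k}\cdot k\cdot\frac{kL}{\log k}=\frac{k^3L^3}{\log^2k}.$$

By Theorem 4, only $O(k^3L/\log^3k)$ of the values of $m$ involved fail to be good, and each occurs with $O(L^2)$ primes $T$. Likewise, only $O(k^3L^3/\log^3k)$ values of $W$ fail to be good. Each of these occurs at most four times, because $T>k$ divides $n-W<k^5$.

So only $O(k^3L^3/\log^3k)$ of these candidates fail, and a successful one remains. □

**7. Discussions and concluding remarks.** Theorems 5 and 6 together give $N(n)\ge n^{1/4-\varepsilon}$ for all large $n$. Equivalently, for large $k$, an orthogonal array of strength two and index one with $k$ columns exists for every number of levels $n\ge k^{4+\varepsilon}$. Taking $X=Ck^3$ in Theorem 4 gives the stronger bound $N(n)\gg n^{1/3}$ for most of the orders considered there. The constants are very large, and the threshold for $n$ is ineffective because Siegel's theorem is used.

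Erdős's question whether $N(n)\gg n^{1/2}$ remains open. Each use of Lemma 2 multiplies the order by at least about $k$, and our argument first combines ingredients of both parities when their orders are about $k^3$. Passing $1/4$ by this method would seem to require such a combination at smaller orders.

## REFERENCES

Abel, R. J. R. and Cheng, Y. W. (1994). Some new MOLS of order $2^np$ for $p$ a prime power. *Australas. J. Combin.* **10** 175–186.

Bailey, M., del Valle, C. and Dukes, P. J. (2020). A lower bound on HMOLS with equal sized holes. arXiv:2008.08788.

Barber, B., Kühn, D., Lo, A. and Osthus, D. (2016). Edge-decompositions of graphs with high minimum degree. *Adv. Math.* **288** 337–385.

Beth, T. (1983). Eine Bemerkung zur Abschätzung der Anzahl orthogonaler lateinischer Quadrate mittels Siebverfahren. *Abh. Math. Sem. Univ. Hamburg* **53** 284–288.

Bose, R. C. and Bush, K. A. (1952). Orthogonal arrays of strength two and three. *Ann. Math. Statist.* **23** 508–524.

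Bose, R. C., Shrikhande, S. S. and Parker, E. T. (1960). Further results on the construction of mutually orthogonal Latin squares and the falsity of Euler's conjecture. *Canad. J. Math.* **12** 189–203.

Brouwer, A. E. and van Rees, G. H. J. (1982). More mutually orthogonal Latin squares. *Discrete Math.* **39** 263–281.

Chowla, S., Erdős, P. and Straus, E. G. (1960). On the maximal number of pairwise orthogonal Latin squares of a given order. *Canad. J. Math.* **12** 204–208.

Erdős, P. (1981). On the combinatorial problems which I would most like to see solved. *Combinatorica* **1** 25–42.

Green, B. and Tao, T. (2010). Linear equations in primes. *Ann. of Math.* **171** 1753–1850.

Hajnal, A. and Szemerédi, E. (1970). Proof of a conjecture of P. Erdős. In *Combinatorial Theory and Its Applications II* 601–623. North-Holland.

Halberstam, H. and Richert, H.-E. (1974). *Sieve Methods.* Academic Press.

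Heath-Brown, D. R. (1985). The ternary Goldbach problem. *Rev. Mat. Iberoamericana* **1** 45–59.

Iwaniec, H. and Kowalski, E. (2004). *Analytic Number Theory.* Amer. Math. Soc.

Khale, T. (2022). An explicit Vinogradov–Korobov zero-free region for Dirichlet $L$-functions. arXiv:2210.06457.

Lu, M. G. (1985). The maximum number of mutually orthogonal Latin squares. *Kexue Tongbao* **30** 154–159.

MacNeish, H. F. (1922). Euler squares. *Ann. of Math.* **23** 221–227.

Maynard, J. (2016). Dense clusters of primes in subsets. *Compos. Math.* **152** 1517–1554.

Qian, P. Z. G., Ai, M. and Wu, C. F. J. (2009). Construction of nested space-filling designs. *Ann. Statist.* **37** 3616–3643.

Rédei, L. (1973). *Lacunary Polynomials over Finite Fields.* North-Holland.

Rogers, K. (1964). A note on orthogonal Latin squares. *Pacific J. Math.* **14** 1395–1397.

Rosin, C. D. (2026). Improved lower bounds for mutually orthogonal Latin squares (MOLS) at 33 orders. arXiv:2611.16299.

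Wilson, R. M. (1972). Cyclotomy and difference families in elementary abelian groups. *J. Number Theory* **4** 17–47.

Wilson, R. M. (1974). Concerning the number of mutually orthogonal Latin squares. *Discrete Math.* **9** 181–198.
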